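\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\textbf{Optimal domain walls in three-dimensional easy-plane ferromagnets}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the minimal energy of a domain wall in the three-dimensional Landau-Lifshitz model with easy-plane anisotropy and the full stray field, for every quality factor, wall angle and wall orientation. The answer is explicit, and it gives the $\Gamma$-limit of the energy at every magnetization of bounded variation. The optimal walls fold into almost horizontal sheets, and develop cross-ties when the wall angle exceeds $90^\circ$. In particular, the quadratic law that Ignat and Merlet conjectured for Bloch walls in the plane fails in space at every angle. We also show that the planar cross-tie energy of Alouges, Rivi\`ere and Serfaty is exact for every quality factor $Q\ge 1/2$.
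\end{abstract}

\section{Introduction}

In an easy-plane ferromagnet, the magnetization is a unit vector field that prefers to lie in a fixed plane, which we call horizontal. The stray field in turn penalizes its divergence. In a large sample the two requirements produce domains separated by thin walls, and the basic quantity of domain theory is the least energy per unit area of such a wall \cite{HS,DKMO}. It depends on the angle $2\theta$ between the magnetizations on the two sides, on the normal $\nu$ of the wall, and on the quality factor $Q$, the ratio of the anisotropy and stray field constants. If the anisotropy has finitely many wells and the stray field is negligible inside the wall, this energy is a geodesic distance on the sphere \cite{ABV}. If the stray field acts at the scale of the wall, the optimal transition need not be one-dimensional, and there is no general method to compute its energy. In this paper we solve the problem for the easy-plane anisotropy, without any reduction of the model.

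Earlier sharp results concern magnetizations that depend on two variables only. Rivi\`ere and Serfaty \cite{RS1,RS2} treated circle-valued fields in the plane, for which N\'eel walls are optimal. Alouges, Rivi\`ere and Serfaty \cite{ARS} allowed sphere-valued fields, in a regime that corresponds to $Q\to\infty$. They found that cross-tie walls take over above $90^\circ$, and that the cost is, in our normalization, $4f(\theta)$, where
\begin{equation}\label{f}
f(\theta)=\begin{cases}\sin\theta-\theta\cos\theta, & 0\le\theta\le\pi/4,\\
\sqrt2-\sin\theta-(\frac\pi2-\theta)\cos\theta, & \pi/4\le\theta\le\pi/2.\end{cases}
\end{equation}
Ignat and Merlet \cite{IMe} studied the opposite planar regime, $Q\to0$. They conjectured that the Bloch wall, of cost $4\sqrt Q\sin^2\theta$, is optimal there, and obtained the sharp bound for $180^\circ$ walls. For a three-dimensional model with two wells, Moser \cite{Mo} proved an estimate on the wall energy, and Ignat and Moser \cite{IMo} showed that a zigzag wall is optimal in a simplified, two-dimensional version. Poliakovsky \cite{P1,P3} obtained upper and lower bounds for general energies with nonlocal terms, in the form of auxiliary variational problems. See \cite{IMo2} for a recent account of how little is known when one-dimensional profiles are not optimal.

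We prove that in three dimensions, for every $Q>0$, the minimal wall energy is
\[
4\,\sqrt{\frac{Q}{1+Q}}\;|\nu'|\,f(\theta),
\]
where $\nu'$ is the horizontal part of the normal (Corollary~\ref{cor:wall}). Its integral over the jump set is the $\Gamma$-limit of the Landau-Lifshitz energy at every admissible magnetization of bounded variation (Theorem~\ref{thm:main}). For a vertical wall this is strictly less than the cost of any transition that does not depend on the vertical variable. It is cubic rather than quadratic for small angles, and at $180^\circ$ it is at most $42\%$ of the Bloch wall energy. The planar conjecture of \cite{IMe} is a different question, which we do not decide.

Our lower bound belongs to the entropy method of Jin and Kohn \cite{JK} and DeSimone, Kohn, M\"uller and Otto \cite{DKMO1}. On the equator we use an entropy that produces the cost \eqref{f} of \cite{ARS}. For finite $Q$ the magnetization may leave the equator at no prohibitive price, so the entropy must be extended to the whole sphere with no loss in the constant. The use of such extensions, corrected by Jacobian terms, goes back to \cite{IMe,IMo}. The new ingredient is an explicit extension, obtained from an isometric embedding of $\Sp^2$ into $\Sp^3$, which is sharp for all $Q$ at once.

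For the upper bound we take the cross-tie pattern of \cite{ARS} and slide its horizontal layers over one another. This makes almost all of its walls nearly horizontal, without changing their projected area. Across a nearly horizontal wall, a small vertical component of the magnetization relieves the stray field, and this produces the factor $\sqrt{Q/(1+Q)}$. The mechanism is that of the zigzag walls in \cite{HS,Mo,IMo}. To pass to general limits we combine mollification, as in \cite{CDL,P0}, with the insertion of cells along the jump set, in the spirit of \cite{P1}.

The paper is organized as follows. In section~\ref{sec:3d} we introduce the three-dimensional model and prove the $\Gamma$-convergence result. In section~\ref{sec:2d} we treat the planar model with finite $Q$. The cross-tie pattern and two auxiliary estimates are presented in the appendix.

\section{The Landau-Lifshitz model}\label{sec:3d}

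Let $\Omega\subset\R^3$ be a bounded Lipschitz domain. We write $x=(x',x_3)$, identify $\R^2$ with $\R^2\times\{0\}$ and $\Sp^1$ with the equator of $\Sp^2$, and set $\be(\vp)=(\cos\vp,\sin\vp,0)$. The standard basis is $e_1,e_2,e_3$.

Consider the sample $L\Omega$, with exchange constant $A_{\rm ex}$, anisotropy constant $K$ and stray field constant $K_d$. After rescaling lengths by $L$ and the energy by $L^2\sqrt{A_{\rm ex}K_d}$, the energy of $m\in H^1(\Omega;\Sp^2)$ is
\begin{equation}\label{E}
E_\e(m)=\int_\Omega\Big(\e|\nabla m|^2+\frac Q\e\,m_3^2\Big)dx+\frac1\e\int_{\R^3}|H_m|^2dx,
\end{equation}
where $\e=L^{-1}\sqrt{A_{\rm ex}/K_d}$ and $Q=K/K_d$. The stray field $H_m\in L^2(\R^3;\R^3)$ solves $\curl H_m=0$ and $\dv(H_m+m1_\Omega)=0$. By the Helmholtz decomposition,
\begin{equation}\label{dual}
\int_{\R^3}|H_m|^2=\min\Big\{\int_{\R^3}|B-m1_\Omega|^2:\ B\in L^2(\R^3;\R^3),\ \dv B=0\Big\}.
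\end{equation}
We fix $Q>0$, let $\e\to0$, and put
\[
q=\frac Q{1+Q},\qquad\text{so that}\qquad Q(1-q)=q.
\]
Constants $C$ may depend on $Q$. In view of \eqref{dual}, we work with the local density
\[
W_\e(m,B)=\e|\nabla m|^2+\frac1\e\big(Q\,m_3^2+|B-m|^2\big),\qquad \dv B=0 .
\]

A wall is described by an element of
\[
\cT=\{\tau=(a,b,\nu)\in\Sp^1\times\Sp^1\times\Sp^2:\ a\ne b,\ (a-b)\cdot\nu=0\}.
\]
Its half-angle $\theta\in(0,\pi/2]$ is given by $|a-b|=2\sin\theta$. We denote by $m_\tau$ the field equal to $a$ for $x\cdot\nu>0$ and to $b$ for $x\cdot\nu<0$, and we define
\begin{equation}\label{sigma}
\sigma(\tau)=4\sqrt q\,|\nu'|\,f(\theta).
\end{equation}
We will use that $f(\theta)=\int_0^\theta\min\{t,\frac\pi2-t\}\sin t\,dt$, and we also need
\[
F(\theta)=\int_0^\theta t\sin t\,dt=\sin\theta-\theta\cos\theta .
\]

Our notation for $BV$ functions is that of \cite{AFP}. If $m\in BV$ is $\Sp^1$-valued and divergence-free, then $(m^+,m^-,\nu_m)\in\cT$ at $\Ha^2$-almost every point of its jump set $J_m$. We set
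\[
\mathcal A=\{m\in BV(\Omega;\Sp^1):\ \dv(m1_\Omega)=0\text{ in }\R^3\},
\]
and, for $m\in BV(\Omega;\Sp^2)$,
\begin{equation}\label{E0}
E_0(m)=\begin{cases}\displaystyle\int_{J_m}\sigma(m^+,m^-,\nu_m)\,d\Ha^2&\text{if }m\in\mathcal A,\\ +\infty&\text{otherwise.}\end{cases}
\end{equation}
To identify $E_0$ as the $\Gamma$-limit we need a lower bound and a recovery sequence. We begin with the calibration behind the lower bound.

For $p\in\Sp^2$, write
\[
p_1+\frac{i\,p_3}{\sqrt2}=r_1e^{i\gamma_1},\qquad p_2+\frac{i\,p_3}{\sqrt2}=r_2e^{i\gamma_2},\qquad r_1,r_2\ge0 .
\]
Since $r_1^2+r_2^2=1$, we have $r_1=\cos\omega$ and $r_2=\sin\omega$ for a unique $\omega\in[0,\pi/2]$. Define
\[
\Psi(p)=\Big(\frac{p_1r_1}{1+r_2},\,-\frac{p_2r_2}{1+r_1},\,0\Big)=\big((1-r_2)\cos\gamma_1,\,-(1-r_1)\cos\gamma_2,\,0\big).
\]
Both $\omega$ and $\Psi$ are Lipschitz on $\Sp^2$ and smooth outside $Z=\{\pm e_1,\pm e_2\}$. We introduce the one-forms
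\[
\alpha_1=-\frac{r_1\,d\gamma_1}{\sqrt2\,(1+r_2)},\qquad \alpha_2=\frac{r_2\,d\gamma_2}{\sqrt2\,(1+r_1)},\qquad \alpha_3=d\omega
\]
on $\Sp^2\setminus Z$, and extend them by zero to $Z$. For an $H^1$ map $m$ into $\Sp^2$, let $G$ be the matrix with entries $G_{ij}=\alpha_i(m)(\partial_jm)$ and rows $G_1,G_2,G_3$, and let
\[
N=\sum_{i<j}(G_{ii}G_{jj}-G_{ij}G_{ji}).
\]

\begin{proposition}[Calibration]\label{prop:cal}
Let $U\subset\R^3$ be open and bounded, $m\in H^1(U;\Sp^2)$, and $B\in L^2(U;\R^3)$ with $\dv B=0$. Then $X=\Psi(m)+\omega(m)B$ has integrable divergence, and
\begin{equation}\label{cal}
2\sqrt q\,|\dv X|\le W_\e(m,B)+2(1-q)\,\e N\qquad\text{a.e. in }U.
\end{equation}
Moreover, for every Lipschitz $\chi$ with compact support in $U$,
\begin{equation}\label{null}
\Big|\int_U\chi N\Big|\le C\int_U|\nabla\chi|\,|\nabla m| .
\end{equation}
\end{proposition}

\begin{proof}
The map $p\mapsto(r_1e^{i\gamma_1},r_2e^{i\gamma_2})$ is the restriction of a linear isometry from $\R^3$ into $\mathbb C^2$. The metric of $\Sp^2$ is therefore $d\omega^2+r_1^2d\gamma_1^2+r_2^2d\gamma_2^2$. It follows that the $\alpha_i$ are bounded, and that
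\begin{equation}\label{metric}
2|G_1|^2+2|G_2|^2+|G_3|^2\le|\nabla m|^2 .
\end{equation}
From $dr_2=r_1d\omega$, $1-r_2=r_1^2/(1+r_2)$ and $r_1\sin\gamma_1=p_3/\sqrt2$, we get
\[
d\Psi_1=-r_1\cos\gamma_1\,d\omega-(1-r_2)\sin\gamma_1\,d\gamma_1=-p_1\,d\omega+p_3\,\alpha_1 .
\]
The computation for $\Psi_2$ is the same, with $dr_1=-r_2d\omega$. Since $\Psi_3=0$, we have
\begin{equation}\label{dPsi}
d\Psi_i+p_i\,d\omega=p_3\,\alpha_i\qquad\text{on }\Sp^2\setminus Z,\quad i=1,2,3 .
\end{equation}
The usual chain rule holds a.e.\ on $\{m\notin Z\}$, while the gradients of $m$, $\Psi(m)$ and $\omega(m)$ vanish a.e.\ on $\{m\in Z\}$. As $\omega(m)\in H^1$ and $\dv B=0$, we obtain
\begin{equation}\label{divX}
\dv X=m_3\tr G+(B-m)\cdot G_3 .
\end{equation}
By Young's inequality and $q/Q=1-q$,
\[
2\sqrt q\,|\dv X|\le\frac1\e\big(Qm_3^2+|B-m|^2\big)+\e(1-q)(\tr G)^2+\e q|G_3|^2 .
\]
Now $(\tr G)^2=\sum_{i,j}G_{ij}G_{ji}+2N\le|G|^2+2N$, and \eqref{cal} follows from \eqref{metric}.

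For \eqref{null}, note that $N=\sum_{i<j}(\alpha_i\wedge\alpha_j)(m)(\partial_im,\partial_jm)$. The reflection $p_1\mapsto-p_1$ preserves $\alpha_2$ and $\alpha_3$. The reflection $p_2\mapsto-p_2$ preserves $\alpha_1$ and $\alpha_3$. The reflection $p_3\mapsto-p_3$ changes the sign of both $\alpha_1$ and $\alpha_2$. Thus each $\alpha_i\wedge\alpha_j$ is invariant under a map that reverses orientation, and its integral over $\Sp^2$ is zero. Lemma~\ref{lem:jac} in the appendix then gives \eqref{null}.
\end{proof}

On the equator, put $\Phi(p)=\Psi(p)+\omega(p)p$. There $\omega(\be(\vp))=\lambda(\vp):=\dist(\vp,\pi\mathbb Z)$, and \eqref{dPsi} gives $d\Phi=\omega\,dp$. Let $O_\beta$ be the rotation by the angle $\beta$ about $e_3$, and $\Phi_\beta(p)=O_\beta\Phi(O_\beta^{-1}p)$. Then
\begin{equation}\label{entropy}
\frac d{d\vp}\Phi_\beta(\be(\vp))=\lambda(\vp-\beta)\,\be'(\vp),
\end{equation}
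and consequently
\begin{equation}\label{jump}
\big[\Phi_\beta(\be(\vp+\theta))-\Phi_\beta(\be(\vp-\theta))\big]\cdot\be(\vp)=-\int_{-\theta}^{\theta}\lambda(\vp-\beta+t)\sin t\,dt .
\end{equation}
For $\vp-\beta=\pi/4$ the right-hand side is $-2f(\theta)$, because
\[
\lambda(\tfrac\pi4+t)-\lambda(\tfrac\pi4-t)=2\min\{t,\tfrac\pi2-t\}\qquad\text{for }0\le t\le\tfrac\pi2 .
\]

\begin{lemma}[Lower semi-continuity]\label{lem:lower}
Let $U\subset\R^3$ be open and bounded, and let $\e_k\to0$. Suppose that $m_k\in H^1(U;\Sp^2)$ converges in $L^1$ to $m\in BV(U;\Sp^2)$, that $B_k\in L^2(U;\R^3)$ is divergence-free, and that
\[
\ell:=\liminf_{k\to\infty}\int_UW_{\e_k}(m_k,B_k)<\infty .
\]
Then $m_3=0$ and $\dv m=0$ in $U$, and
$\ell\ge\int_{J_m}\sigma(m^+,m^-,\nu_m)\,d\Ha^2$.
\end{lemma}

\begin{proof}
We pass to a subsequence along which the energies tend to $\ell$, and their densities converge weakly-$*$ to a measure $\mu$ with $\mu(U)\le\ell$. The energy bound gives $m_3=0$ and $B_k\to m$ in $L^2$. Hence $\dv m=0$, and $\Psi(m_k)+\omega(m_k)B_k\to\Phi(m)$ in $L^1$. It also gives $\e_k\int_U|\nabla m_k|\to0$. For $\chi\in C_c^\infty(U)$, we multiply \eqref{cal} by $|\chi|$, apply \eqref{null} to $|\chi|$, and let $k\to\infty$. This yields
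\[
2\sqrt q\,\Big|\int_U\Phi(m)\cdot\nabla\chi\Big|\le\int_U|\chi|\,d\mu .
\]
The energy is invariant under simultaneous rotations of $x$, $m$ and $B$ about $e_3$. Therefore
\begin{equation}\label{prod}
\mu\ge2\sqrt q\,|\dv\Phi_\beta(m)|\qquad\text{for every }\beta .
\end{equation}
The field $\Phi_\beta(m)$ is in $BV$, and the restriction of \eqref{prod} to $J_m$ shows that $\mu$ dominates the measure with density
\[
2\sqrt q\,\big|(\Phi_\beta(m^+)-\Phi_\beta(m^-))\cdot\nu_m\big|
\]
with respect to $\Ha^2$ on $J_m$. The same is then true for the supremum of these densities over rational $\beta$, which by continuity is the supremum over all $\beta$.

At almost every jump point, the traces are $\be(\vp\pm\theta)$ for some $\vp$. Their difference is parallel to $\be'(\vp)$, so $\nu_m'=\pm|\nu_m'|\be(\vp)$. By \eqref{jump} with $\beta=\vp-\pi/4$, the supremum is at least $4\sqrt q\,|\nu_m'|f(\theta)$.
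\end{proof}

We turn to the upper bound. In order to add and cut off perturbations freely, we use the inverse stereographic projection
\[
\Pi(z)=\frac{(2z,\,1-|z|^2)}{1+|z|^2},\qquad z\in\R^2,
\]
which is smooth, $2$-Lipschitz, and equal to the identity on $\Sp^1$. By a \emph{perturbation} we mean a pair $w=(\zeta,A)$ of bounded Lipschitz maps $\zeta:\R^3\to\R^2$ and $A:\R^3\to\R^3$. Fix a smooth radial mollifier $\rho$ supported in the unit ball, and let $\rho_\e=\e^{-3}\rho(\cdot/\e)$. For a bounded $m:\R^3\to\R^2$ we set
\begin{align*}
W_\e[m,w]&=W_\e\big(\Pi(\rho_\e*m+\zeta),\ m+\curl A\big),\\
d_\e m(x)&=\frac1\e\,\frac3{4\pi}\int_{|y|<1}|m(x+\e y)-m(x)|^2dy .
\end{align*}
At a point $x$ where $m(x)\in\Sp^1$, we have $|\Pi_3(z)|\le|\Pi(z)-m(x)|\le2|z-m(x)|$ for all $z$. Also, $|\rho_\e*m-m|^2+\e^2|\nabla\rho_\e*m|^2\le C\e\,d_\e m$. Hence, at such points,
\begin{equation}\label{crude}
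W_\e[m,w]\le C\Big(d_\e m+\e|\nabla\zeta|^2+\frac{|\zeta|^2+|\curl A|^2}\e\Big).
\end{equation}

For $\tau=(a,b,\nu)\in\cT$, a \emph{cell} is an open cube $\cC$ of side $\Lambda\ge2$, centered at the origin, with two faces normal to $\nu$. We define
\[
\kappa(\tau)=\inf\Big\{\frac1{\Lambda^2}\int_{\cC}W_1[m_\tau,w]:\ \cC\text{ a cell},\ w\text{ has compact support in }\cC\Big\}.
\]
This quantity is unchanged by rotations and reflections of the horizontal plane, and by the substitution $(a,b,\nu)\mapsto(b,a,-\nu)$. In estimating it we may therefore assume that
\begin{equation}\label{normal}
a=\be(\theta),\qquad b=\be(-\theta),\qquad \nu=(\nu_1,0,\nu_3),\qquad\nu_1\ge0 .
\end{equation}
Let $c_0$ be the mean of $|y_1|$ over the unit ball. For every cell,
\begin{equation}\label{flat}
\int_{\cC}d_1m_\tau=c_0\Lambda^2|a-b|^2 .
\end{equation}

\begin{lemma}[Insertion of cells]\label{lem:insert}
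Let $g:\cT\to[0,\infty)$ be continuous, with $\kappa\le g$. Let $m\in BV_{\rm loc}(\R^3;\R^2)$ with $|m|\le1$, and let $U$ be a bounded open set such that $|m|=1$ and $\dv m=0$ in $U$, and $\Ha^2(J_m\cap\partial U)=0$. Then there are perturbations $w_\e$, whose supports are compact in $U$ and have volume tending to zero, such that
\[
\limsup_{\e\to0}\int_UW_\e[m,w_\e]\le\int_{J_m\cap U}g(m^+,m^-,\nu_m)\,d\Ha^2 .
\]
\end{lemma}

\begin{proof}
Let $\Sigma=J_m\cap U$ and $\tau(x)=(m^+,m^-,\nu_m)(x)$. Let $j$ be the finite measure with density $|m^+-m^-|^2$ with respect to $\Ha^2$ on $\Sigma$. Recall that $m(x+\e\,\cdot)\to m_{\tau(x)}$ in $L^1_{\rm loc}$ for $x\in\Sigma$. Fix $\eta\in(0,1/2)$.

For each $\tau=(a,b,\nu)\in\cT$, choose a cell $\cC$ and a perturbation $w$ with compact support in $\cC$ such that the inequalities
\begin{equation}\label{cell}
\int_{\cC}W_1[v,w]<\Lambda^2\big(g(\tau)+\eta|a-b|^2\big),\qquad \int_{\cC}d_1v>(1-\eta)c_0\Lambda^2|a-b|^2
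\end{equation}
hold for $v=m_\tau$. This is possible by $\kappa\le g$ and \eqref{flat}. On the set $\{|v|\le1\}$ both integrals are continuous for the norm of $L^1(\cC^+)$, where $\cC^+$ is the $1$-neighborhood of $\cC$. Hence there are $\delta>0$ and a neighborhood $\mathcal N_\tau$ of $\tau$ with the following properties for all $\tilde\tau=(\tilde a,\tilde b,\tilde\nu)\in\mathcal N_\tau$. First, \eqref{cell} holds whenever $|v|\le1$ and $\|v-m_{\tilde\tau}\|_{L^1(\cC^+)}<\delta$. Second, $\tilde\nu\cdot\nu\ge1-\eta$, and
\begin{equation}\label{near}
g(\tau)+\eta|a-b|^2\le g(\tilde\tau)+2\eta|\tilde a-\tilde b|^2,\qquad |a-b|^2\ge(1-\eta)|\tilde a-\tilde b|^2 .
\end{equation}

Countably many $\mathcal N_\tau$ cover $\cT$, and countably many $C^1$ surfaces cover almost all of $\Sigma$. By Egorov's theorem and inner regularity, we find disjoint compact sets $K_1,\dots,K_n\subset\Sigma$ with $j(\Sigma\setminus\bigcup K_i)<\eta$, and triples $\tau_i=(a_i,b_i,\nu^i)$, such that for each $i$:
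\begin{itemize}
\item $\tau(x)\in\mathcal N_{\tau_i}$ for $x\in K_i$;
\item the convergence $m(x+\e\,\cdot)\to m_{\tau(x)}$ in $L^1(\cC_i^+)$ is uniform for $x\in K_i$;
\item $K_i$ lies in a $C^1$ graph over the plane $(\nu^i)^\perp$.
\end{itemize}
Here $\cC_i$, $\Lambda_i$ and $w_i=(\zeta_i,A_i)$ are the objects chosen for $\tau_i$. The projection $K_i'$ of $K_i$ on that plane has area between $(1-\eta)\Ha^2(K_i)$ and $\Ha^2(K_i)$.

Consider in $(\nu^i)^\perp$ the square lattice of mesh $\Lambda_i\e$ parallel to the edges of $\cC_i$. Averaged over its translates, the number of its points in $K_i'$ is $|K_i'|/(\Lambda_i\e)^2$. We can therefore select $\lfloor|K_i'|/(\Lambda_i\e)^2\rfloor$ points $x\in K_i$ that lie over distinct points of one translate. For small $\e$, all the resulting cubes $x+\e\cC_i$ are disjoint and compactly contained in $U$. Their union $U_\e$ has volume $O(\e)$. On each cube we set
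\[
w_\e=\Big(\zeta_i\Big(\frac{\cdot-x}\e\Big),\ \e A_i\Big(\frac{\cdot-x}\e\Big)\Big),
\]
and we let $w_\e=0$ outside $U_\e$.

For small $\e$, \eqref{cell} applies to $v=m(x+\e\,\cdot)$ at all the selected points. After rescaling and summing, \eqref{near} gives
\begin{gather*}
\int_{U_\e}W_\e[m,w_\e]\le\int_\Sigma g(\tau(x))\,d\Ha^2+2\eta\,j(\Sigma),\\
\liminf_{\e\to0}\int_{U_\e}d_\e m\ge(1-\eta)^3c_0\,(j(\Sigma)-\eta).
\end{gather*}
On the other hand, $\limsup_{\e\to0}\int_Ud_\e m\le c_0\,j(\Sigma)$, by Lemma~\ref{lem:bv} applied to $\overline U$. Thus \eqref{crude} yields
\[
\limsup_{\e\to0}\int_{U\setminus U_\e}W_\e[m,w_\e]\le C\limsup_{\e\to0}\int_{U\setminus U_\e}d_\e m\le C\eta\,(1+j(\Sigma)).
\]
A diagonal argument as $\eta\to0$ completes the proof.
\end{proof}

The next lemma allows us to estimate $\kappa$ with periodic competitors.

\begin{lemma}\label{lem:per}
Let $\tau\in\cT$ and $\e>0$. Let $w=(\zeta,A)$ be a perturbation that is periodic with respect to a lattice in $\nu^\perp$ with cell area $S$, and let $P\subset\R^3$ be a fundamental domain for this lattice. If $\nabla\zeta$, $\zeta$ and $\curl A$ belong to $L^2(P)$, then
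\[
\kappa(\tau)\le\frac1S\int_PW_\e[m_\tau,w].
\]
\end{lemma}

\begin{proof}
By scaling we may take $\e=1$. Let $\cC_\Lambda$ be homothetic cells of side $\Lambda$. For every periodic $\Theta\ge0$ that is integrable on $P$, we have $\Lambda^{-2}\int_{\cC_\Lambda}\Theta\to S^{-1}\int_P\Theta$ as $\Lambda\to\infty$. Fix $\eta\in(0,1)$, and take $\chi\in C_c^\infty(\cC_\Lambda;[0,1])$ with $\chi=1$ on $\cC_{(1-\eta)\Lambda}$ and $|\nabla\chi|\le C/(\eta\Lambda)$. Since $w$ is bounded, \eqref{crude} gives
\[
W_1[m_\tau,\chi w]\le C\Theta+C_w|\nabla\chi|^2,\qquad\Theta=d_1m_\tau+|\nabla\zeta|^2+|\zeta|^2+|\curl A|^2 .
\]
We use this on $\cC_\Lambda\setminus\cC_{(1-\eta)\Lambda}$, and note that $\int|\nabla\chi|^2\le C\Lambda/\eta^2$. Dividing by $\Lambda^2$ and letting $\Lambda\to\infty$, we find
\[
\kappa(\tau)\le\frac1S\int_PW_1[m_\tau,w]+\frac{C\eta}S\int_P\Theta .
\]
Now let $\eta\to0$.
\end{proof}

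\begin{lemma}[One-dimensional profiles]\label{lem:1d}
There is a constant $C_1$, depending only on $Q$, such that
\[
\kappa(\tau)\le g_1(\tau):=4\big(\sqrt q+C_1|\nu'|^2\big)\,|\nu'|\,F(\theta)\qquad\text{for all }\tau\in\cT .
\]
\end{lemma}

\begin{proof}
Assume \eqref{normal}. For $|\vp|\le\theta$, let $k(\vp)=\cos\vp-\cos\theta\in[0,1]$. We join $b$ to $a$ by the curve
\[
p(\vp)=\frac{\be(\vp)+\xi(\vp)e_3}{\sqrt{1+\xi(\vp)^2}},\qquad \xi=-(1-q)\nu_1\nu_3\,k .
\]
It satisfies $0<|p'|\le\sqrt{1+\nu_1^2}$ and $|p_3|\le(1-q)\nu_1k$. Since $\nu_3^2=1-\nu_1^2$,
\[
(p-a)\cdot\nu=\frac{\nu_1\cos\vp+\nu_3\xi}{\sqrt{1+\xi^2}}-\nu_1\cos\theta=\nu_1k\,\big(q+O(\nu_1^2)\big).
\]
Let $V=Qp_3^2+((p-a)\cdot\nu)^2$. Because $Q(1-q)^2+q^2=q$, we have $V\le\nu_1^2k^2(q+C\nu_1^2)$. Together with $\int_{-\theta}^\theta k=2F(\theta)$, this gives, for a suitable $C_1$,
\begin{equation}\label{length}
2\int_{-\theta}^\theta\sqrt V\,|p'|\,d\vp\le g_1(\tau).
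\end{equation}

We parametrize the curve as in \cite{Mod}. For $\eta>0$, let $\vp(t)$ pass from $-\theta$ to $\theta$, in finite time, according to $\dot\vp=\sqrt{V+\eta}/|p'|$, and extend it by constants. Set
\[
M(x)=p(\vp(x\cdot\nu)),\qquad B=M-((M-a)\cdot\nu)\,\nu .
\]
Then $W_1(M,B)=|p'|^2\dot\vp^2+V$, and its integral in $t$ is at most $2\int_{-\theta}^{\theta}\sqrt{V+\eta}\,|p'|\,d\vp$.

The difference $B-m_\tau$ has the form $T(x\cdot\nu)$, where $T$ is bounded, compactly supported and orthogonal to $\nu$. Hence it is the curl of $A=-\nu\times\int_{-\infty}^{x\cdot\nu}T$. The curve avoids the south pole, so $\zeta=\Pi^{-1}(M)-\rho*m_\tau$ is Lipschitz, and it vanishes for large $|x\cdot\nu|$. For $w=(\zeta,A)$ we have $W_1[m_\tau,w]=W_1(M,B)$. We conclude by Lemma~\ref{lem:per} and \eqref{length}, letting $\eta\to0$.
\end{proof}

We now apply these profiles to a folded wall.

\begin{lemma}[Construction]\label{lem:upper}
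For all $\tau\in\cT$ we have $\kappa(\tau)\le\sigma(\tau)$.
\end{lemma}

\begin{proof}
Assume \eqref{normal}. If $\nu_1=0$, then $\kappa(\tau)=0$ by Lemma~\ref{lem:1d}, so let $\nu_1>0$. Let $u_0,u$ and $v_0,v$ be the planar stream functions and fields of Lemma~\ref{lem:tie}. For $R>0$ we set
\[
h_0(t)=\frac{\nu_3}{\nu_1}\,t\,e_1,\qquad h(t)=h_0(t)+R\,\be(t),\qquad m^R(x)=v(x'+h(x_3)).
\]
The field $m^R$ is $\Sp^1$-valued, divergence-free and in $BV_{\rm loc}$. Moreover, $m_\tau(x)=v_0(x'+h_0(x_3))$, so that
\[
m^R-m_\tau=\curl(\psi e_3),\qquad\psi(x)=u(x'+h(x_3))-u_0(x'+h_0(x_3)),
\]
and $\psi$ is bounded and Lipschitz. All these functions are periodic for the lattice in $\nu^\perp$ generated by $e_2$ and $2\pi(-\nu_3/\nu_1,0,1)$, whose cell area is $S=2\pi/\nu_1$. As fundamental domain we take
\[
P=\R\times(t_0,t_0+1)\times(0,2\pi),
\]
with $t_0$ such that $\Ha^2(J_{m^R}\cap\partial P)=0$.

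Let $n$ be the normal to $J_v$, and $\theta_v$ the half-angle of the jump of $v$. The normal to $J_{m^R}$ is $(n,\,n\cdot h')/\sqrt{1+(n\cdot h')^2}$, and the area element is $\sqrt{1+(n\cdot h')^2}\,d\Ha^1dx_3$. Therefore
\begin{align*}
I_R&:=\frac1S\int_{J_{m^R}\cap P}g_1\,d\Ha^2\\
&=\frac{4\nu_1}{2\pi}\int_0^{2\pi}\!\!\int_{J_v\cap(\R\times[0,1))}\Big(\sqrt q+\frac{C_1}{1+(n\cdot h'(t))^2}\Big)F(\theta_v)\,d\Ha^1dt .
\end{align*}
For each $n$ and almost every $t$, we have $|n\cdot h'(t)|\to\infty$ as $R\to\infty$. By \eqref{tiecost} and dominated convergence,
\begin{equation}\label{IR}
\lim_{R\to\infty}I_R=4\sqrt q\,\nu_1f(\theta)=\sigma(\tau).
\end{equation}

It remains to show that $\kappa(\tau)\le I_R$ for fixed $R$. The first component of $x'+h(x_3)$ is $x\cdot\nu/\nu_1+R\cos x_3$. Hence \eqref{tiedecay} implies that $m^R-m_\tau\in L^2(P)$. It also controls the layers $P_k=P\cap\{k\le|x\cdot\nu|\le k+1\}$ for large $k$. Indeed, for $\e\le1$ and $|y|\le1$, the increment $|m^R(x+\e y)-m^R(x)|$ is at most $C_R/k$ on $P_k$, and its integral over $P_k$ is at most $C_R\,\e/k$. Here $C_R$ depends on $R$ and $\tau$. Summing over the layers, we obtain, for large $T$,
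\begin{equation}\label{tail}
\int_{P\cap\{|x\cdot\nu|\ge T\}}d_\e m^R\le\frac{C_R}T\qquad\text{for all }\e\le1 .
\end{equation}

For almost every $T$, Lemma~\ref{lem:insert} applies to $m^R$ with $g=g_1$ and $U=P\cap\{|x\cdot\nu|<T\}$. We extend the resulting $w_\e$ periodically. By \eqref{crude} and \eqref{tail},
\[
\limsup_{\e\to0}\frac1S\int_PW_\e[m^R,w_\e]\le I_R+\frac{C_R}T .
\]
Finally, $W_\e[m^R,w_\e]=W_\e[m_\tau,\tilde w_\e]$, where
\[
\tilde w_\e=w_\e+\big(\rho_\e*(m^R-m_\tau),\ \psi e_3\big),
\]
and $\tilde w_\e$ satisfies the hypotheses of Lemma~\ref{lem:per}. Thus $\kappa(\tau)\le I_R+C_R/T$. We let $T\to\infty$, and then use \eqref{IR}.
\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain, $Q>0$, and $m\in BV(\Omega;\Sp^2)$.
\begin{description}
\item[(i)] If $m_\e\in H^1(\Omega;\Sp^2)$ and $m_\e\to m$ in $L^1$, then $\liminf_{\e\to0}E_\e(m_\e)\ge E_0(m)$.
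\item[(ii)] There are $m_\e\in H^1(\Omega;\Sp^2)$ with $m_\e\to m$ in $L^1$ and $E_\e(m_\e)\to E_0(m)$.
\end{description}
In particular, for $m\in\mathcal A$, and with $2\sin\theta=|m^+-m^-|$,
\[
\Big(\Gamma\text{-}\lim_{\e\to0}E_\e\Big)(m)=4\sqrt{\frac Q{1+Q}}\int_{J_m}|\nu_m'|\,f(\theta)\,d\Ha^2 .
\]
\end{theorem}

\begin{proof}
For (i), we may restrict to a sequence $\e_k\to0$ along which the energies converge to a finite lower limit. The stray fields then tend to zero in $L^2(\R^3)$, so $\dv(m1_\Omega)=0$ in $\R^3$. The rest is Lemma~\ref{lem:lower}, with $B_k=m_{\e_k}+H_{m_{\e_k}}$.

For (ii), suppose first that $m\notin\mathcal A$. Maps $\Pi(z)$ with $z$ smooth are dense in $L^1(\Omega;\Sp^2)$, and by (i) any family converging to $m$ will do. Now let $m\in\mathcal A$. It has an extension $\bar m\in BV(\R^3;\R^2)$ with $|D\bar m|(\partial\Omega)=0$, see \cite[Proposition~3.21]{AFP}. Projecting onto the unit disk, we may assume that $|\bar m|\le1$. By Lemma~\ref{lem:upper}, we can apply Lemma~\ref{lem:insert} with $g=\sigma$ and $U=\Omega$. With $w_\e=(\zeta_\e,A_\e)$ as given there, set
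\[
m_\e=\Pi(\rho_\e*\bar m+\zeta_\e),\qquad B_\e=m1_\Omega+\curl A_\e .
\]
Then $m_\e\to m$ in $L^1(\Omega)$. The field $B_\e$ is divergence-free in $\R^3$ and vanishes outside $\Omega$. By \eqref{dual}, $E_\e(m_\e)\le\int_\Omega W_\e[\bar m,w_\e]$, and the upper limit of the right-hand side is at most $E_0(m)$.
\end{proof}

The same lemmas solve the minimization problem for a single wall.

\begin{corollary}\label{cor:wall}
Let $\tau=(a,b,\nu)\in\cT$. Consider all pairs $m\in H^1_{\rm loc}(\R^3;\Sp^2)$, $B\in L^2_{\rm loc}(\R^3;\R^3)$ with $\dv B=0$ that are periodic for some lattice in $\nu^\perp$ and satisfy $m=B=m_\tau$ for large $|x\cdot\nu|$. The infimum of $\int W_1(m,B)$ per unit area of $\nu^\perp$ is $\sigma(\tau)$.
\end{corollary}

\begin{proof}
For the lower bound, apply Lemma~\ref{lem:lower} to $m(\cdot/\e)$ and $B(\cdot/\e)$ in a centered unit cube with two faces normal to $\nu$. For the upper bound, repeat periodically the competitors in the definition of $\kappa(\tau)$, and use Lemma~\ref{lem:upper}.
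\end{proof}

\begin{remark}
Inequality \eqref{prod} holds for every $L^1$ limit of a sequence with bounded energy, but we construct recovery sequences only for limits of bounded variation. Also, no strong compactness statement can accompany Theorem~\ref{thm:main}, because horizontal walls are free. In a vertical circular cylinder centered on the $x_3$-axis, the fields $\operatorname{sign}(\sin kx_3)\,(-x_2,x_1,0)/|x'|$ belong to $\mathcal A$, have $E_0=0$, and converge weakly to zero. A diagonal sequence of their recovery sequences has vanishing energy and no subsequence that converges in $L^1$.
\end{remark}

\section{The planar energy}\label{sec:2d}

We now compare the result with the model in which $m$ does not depend on $x_3$. Let $D\subset\R^2$ be a bounded Lipschitz domain. For $m\in H^1(D;\Sp^2)$, let
\[
E^{\rm pl}_\e(m)=\int_D\Big(\e|\nabla m|^2+\frac Q\e\,m_3^2\Big)+\frac1\e\int_{\R^2}|H_m|^2,
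\]
where $H_m\in L^2(\R^2;\R^2)$ is curl-free and $\dv(H_m+m'1_D)=0$. This is the energy of \cite{ARS} and of \cite{IMe}, at a fixed quality factor.

\begin{theorem}\label{thm:2d}
Let $m\in BV(D;\Sp^1)$ with $\dv(m1_D)=0$ in $\R^2$. If $m_\e\to m$ in $L^1$, then
\[
\liminf_{\e\to0}E^{\rm pl}_\e(m_\e)\ge4\min\{1,\sqrt{2Q}\}\int_{J_m}f(\theta)\,d\Ha^1 .
\]
For $Q\ge1/2$ this bound is attained, so the $\Gamma$-limit at $m$ is $4\int_{J_m}f(\theta)\,d\Ha^1$.
\end{theorem}

\begin{proof}
Let $c=\min\{1,\sqrt{2Q}\}$. For fields that do not depend on $x_3$, the third column of $G$ vanishes. Hence $N=G_{11}G_{22}-G_{12}G_{21}$ and $(\tr G)^2\le|G_1|^2+|G_2|^2+2N$. By \eqref{divX} and \eqref{metric},
\begin{align*}
2c\,|\dv X|&\le\frac1\e\big(Qm_3^2+|B-m|^2\big)+2\e(\tr G)^2+\e|G_3|^2\\
&\le W_\e(m,B)+4\e N .
\end{align*}
The proof of Lemma~\ref{lem:lower}, in $U=D\times(0,1)$ and with $c$ in place of $\sqrt q$, gives the lower bound.

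Lemmas~\ref{lem:insert}, \ref{lem:per} and \ref{lem:bv} hold in the plane with the same proofs. One uses squares instead of cubes, and potentials $A$ parallel to $e_3$. In Lemma~\ref{lem:1d} we now have $\nu=e_1$ and $\xi=0$, so $V=k^2$ and the profile costs $4F(\theta)$. We repeat the second half of the proof of Lemma~\ref{lem:upper} with $v$ in place of $m^R$ and $4F(\theta)$ in place of $g_1$. By \eqref{tiecost}, the planar cell energy is at most $4f(\theta)$. The recovery sequence is then obtained as in Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
For every $Q>0$ we have $\sqrt q<\min\{1,\sqrt{2Q}\}$. Thus the dependence on $x_3$ strictly lowers the energy of every vertical wall. The charge-free vertical Bloch wall follows a half circle of radius $\sin\theta$ and costs $4\sqrt Q\sin^2\theta$. The ratio of the optimal energy to this cost is $f(\theta)/(\sqrt{1+Q}\,\sin^2\theta)$. It equals $(\sqrt2-1)/\sqrt{1+Q}$ for $180^\circ$ walls, and tends to zero with $\theta$, uniformly in $Q$.
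\end{remark}

\section{Appendix}

\subsection{The cross-tie pattern}

The pattern below and its cost are due to Alouges, Rivi\`ere and Serfaty \cite{ARS}. We give a direct derivation, since we need its stream function and its decay. For $y\in\R^2$ and $\theta\in(0,\pi/2]$, let
\[
u_0(y)=y_2\cos\theta-|y_1|\sin\theta,\qquad v_0=(\partial_2u_0,-\partial_1u_0),
\]
so that $v_0=\be(\pm\theta)$ for $\pm y_1>0$.

\begin{lemma}\label{lem:tie}
There is a Lipschitz function $u$ such that $u-u_0$ is bounded and $1$-periodic in $y_2$, the field $v=(\partial_2u,-\partial_1u)$ belongs to $BV_{\rm loc}(\R^2;\Sp^1)$, and
\begin{gather}
|v(y)-v_0(y)|\le\frac{C}{1+|y_1|},\qquad |Dv|([t,t+1]\times[0,1])\le\frac{C}{1+|t|},\label{tiedecay}\\
\int_{J_v\cap(\R\times[0,1))}F(\theta_v)\,d\Ha^1=f(\theta),\label{tiecost}
\end{gather}
where $\theta_v$ is the half-angle of the jump of $v$.
\end{lemma}

\begin{proof}
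If $\theta\le\pi/4$, take $u=u_0$. Otherwise $c=\cos\theta<1/\sqrt2$. Let
\[
L(y)=\begin{cases}|y|&\text{if }|y_2|\le|y_1|,\\ (|y_1|+|y_2|)/\sqrt2&\text{if }|y_2|\ge|y_1|.\end{cases}
\]
This is the support function of $\{p\in\Sp^1:|p_2|\le1/\sqrt2\}$, so it is convex. For $y_1\ne0$ it is locally $C^{1,1}$, with $|\nabla L|=1$ and $|\nabla^2L|\le1/|y|$. We define
\[
u(y)=\max_{j\in\mathbb Z}\,\big[cj-L(y_1,y_2-j)\big].
\]
Since $L(y)\ge|y_2|/\sqrt2$, only finitely many indices compete on a bounded set. The function $u$ is Lipschitz and even in $y_1$, and $u(y_1,y_2+1)=u(y)+c$.

Let $y_1>0$. The concave function $t\mapsto ct-L(y_1,y_2-t)$ has its only maximum at $t_*=y_2+y_1\cot\theta$. Its value there is $u_0(y)$, and $\nabla L(y_1,y_2-t_*)=(\sin\theta,-c)$. A maximizing integer is within distance $1$ of $t_*$. Hence $0\le u_0-u\le2$ and $|v-v_0|\le1/y_1$.

The function $L(y_1,y_2-1)-L(y_1,y_2)$ is nonincreasing in $y_2$, from $1/\sqrt2$ to $-1/\sqrt2$, and its derivative is negative wherever it lies strictly between these values. Its level set at height $c$ is therefore a $C^1$ graph $y_2=\gamma(y_1)$. By concavity, the index $j$ is the maximizer between the graphs of $\gamma+j-1$ and $\gamma+j$. There
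\[
v=(-\partial_2L,\partial_1L)(y_1,y_2-j)=\be(\vp),\qquad \frac\pi4\le\vp\le\frac{3\pi}4,
\]
and $|\nabla v|\le1/|y-(0,j)|$. When one crosses a graph upwards, $v_1$ increases. So the angle jumps from $\vp_0+\theta_v$ down to $\vp_0-\theta_v$, both in $[\pi/4,3\pi/4]$. Because $\dv v=0$, the upward normal is $\be(\vp_0)$, and in particular $|\gamma'|\le1$. The size of the jump is at most $2/y_1$. With their counterparts for $y_1<0$, these facts show that $v\in BV_{\rm loc}$ and prove \eqref{tiedecay}.

To prove \eqref{tiecost}, we compute the measure $\dv\Phi_\beta(v)$ for $\beta=-\pi/4$. By \eqref{entropy} and $\dv v=0$, it is concentrated on $J_v$. The function $\lambda(\cdot+\pi/4)$ has slope $1$ on $[-\pi/4,\pi/4]+\pi\mathbb Z$ and slope $-1$ elsewhere. We apply \eqref{jump} to each kind of jump.
\begin{itemize}
\item On the graphs in $y_1>0$, the slope is $-1$, and the angle decreases in the direction of $\be(\vp_0)$. The density is $-2F(\theta_v)$.
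\item On the graphs in $y_1<0$, the angles are the opposite ones. The slope is again $-1$, and the angle increases upwards, while $\be(-\vp_0)$ points downwards. The density is again $-2F(\theta_v)$.
\item On the axis $y_1=0$, outside a discrete set, the left and right traces are either $\be(-\pi/4)$ and $\be(\pi/4)$, or $\be(5\pi/4)$ and $\be(3\pi/4)$. The slope is $1$, and in both cases the density is $-2F(\pi/4)=-2F(\theta_v)$.
\end{itemize}
By periodicity and \eqref{tiedecay}, the total mass of $\dv\Phi_\beta(v)$ in $\R\times[0,1)$ is
\[
\big[\Phi_\beta(\be(\theta))-\Phi_\beta(\be(-\theta))\big]\cdot e_1=-2f(\theta),
\]
which proves \eqref{tiecost}.
\end{proof}

\subsection{Two auxiliary estimates}

\begin{lemma}\label{lem:jac}
Let $\vartheta$ be a bounded two-form on $\Sp^2$, continuous outside a finite set $Z$, with $\int_{\Sp^2}\vartheta=0$. For $m\in H^1(U;\Sp^2)$ and $\chi$ Lipschitz with compact support in $U$,
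\[
\Big|\int_U\chi\,\vartheta(m)(\partial_im,\partial_jm)\Big|\le C\|\vartheta\|_\infty\int_U|\nabla\chi|\,|\nabla m| .
\]
\end{lemma}

\begin{proof}
Suppose first that $\vartheta$ is smooth. Solving the Poisson equation on the sphere gives a smooth one-form $\varpi$ with $d\varpi=\vartheta$. It satisfies $\|\varpi\|_\infty\le C\|\vartheta\|_\infty$, since the gradient of the Green function is integrable. Extend $\varpi$ to a smooth, compactly supported one-form on $\R^3$. The identity
\[
\int_U\chi\,d\varpi(m)(\partial_im,\partial_jm)=\int_U\big(\partial_j\chi\,\varpi(m)(\partial_im)-\partial_i\chi\,\varpi(m)(\partial_jm)\big)
\]
holds for smooth maps into $\R^3$, and by density for all maps in $H^1(U;\R^3)$. This gives the estimate.

In general, we approximate $\vartheta$ by smooth forms of zero integral that are bounded by $2\|\vartheta\|_\infty$ and converge pointwise outside $Z$. Since $\nabla m=0$ a.e.\ on $\{m\in Z\}$, we conclude by dominated convergence.
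\end{proof}

The last estimate is a localized form of a formula of Poliakovsky \cite{P4}.

\begin{lemma}\label{lem:bv}
If $m\in BV_{\rm loc}(\R^3;\R^2)$, $|m|\le1$, and $K$ is compact, then
\[
\limsup_{\e\to0}\int_Kd_\e m\le c_0\int_{J_m\cap K}|m^+-m^-|^2\,d\Ha^2 .
\]
\end{lemma}

\begin{proof}
Fix $y$ with $0<|y|<1$, and let $h=\e|y|\le1$. Consider a line parallel to $y$, parametrized by arclength, on which the restriction $z$ of $m$ is locally $BV$. Let $K'$ be the corresponding section of $K$. From $|z(t+h)-z(t)|\le|Dz|([t,t+h])$ and Fubini's theorem,
\[
\frac1h\int_{K'}|z(t+h)-z(t)|^2dt\le(|Dz|\otimes|Dz|)\big\{(s,s'):|s-s'|\le h,\ \dist(s,K')\le h\big\}.
\]
As $h\to0$, the right-hand side decreases to $\sum_{s\in J_z\cap K'}|z^+-z^-|^2$. The left-hand side is also bounded by $2|Dz|(\{\dist(\cdot,K')\le1\})$, whose integral over the lines is bounded uniformly in $y$. By the slicing theorem \cite[Theorem~3.108]{AFP}, the jump points and traces of $z$ are those of $m$ on almost every line. Fatou's lemma and the area formula now give
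\[
\limsup_{\e\to0}\frac1\e\int_K|m(x+\e y)-m(x)|^2dx\le\int_{J_m\cap K}|m^+-m^-|^2\,|\nu_m\cdot y|\,d\Ha^2 .
\]
We average over $y$, using the same domination once more.
\end{proof}

\end{document}
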